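\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mon}{\mathsf{Mon}}
\newcommand{\St}{\mathsf{St}}
\newcommand{\Dep}{\mathsf{Dep}}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{From Uniformly Random Codes to Explicit Constructions:\\ Local Properties Beyond Linearity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derandomize uniformly random codes with respect to all local coordinate-wise linear (LCL) properties. For every rate and locality, we construct an explicit code over a constant-size alphabet that avoids every LCL property avoided by a uniformly random code of slightly larger rate. Earlier frameworks achieve this for random \emph{linear} codes, whose list sizes for list recovery are exponentially worse.

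The construction gives explicit codes of rate $R$ that are list-recoverable in deterministic polynomial time at radius $1-R-\eps$, with input lists of size $\ell$ and output lists of size $\lfloor \ell/\eps\rfloor$. This is exactly the list size of a uniformly random code, and no code can go below $(\ell-R)/\eps-1$.

Our codes append low-degree polynomial hashes to a folded algebraic-geometry code. The analysis counts zeros of a folded Wronskian built from monomials in the derivatives of the messages.
\end{abstract}

\section{Introduction}

The simplest way to obtain a good code is to choose its codewords independently at random. A first-moment calculation then tells us which small configurations of codewords occur. Calculations of this kind supply the standard benchmarks for list decoding and list recovery, but they give no efficient encoder.

For random \emph{linear} codes over large alphabets, such benchmarks can now be met explicitly. Jeronimo and Shagrithaya~\cite{JS25} showed that the Alon--Edmonds--Luby (AEL) construction matches random linear codes on all local coordinate-wise linear (LCL) properties, a class introduced in~\cite{LMS25}. Subspace design codes do the same~\cite{BCDZ25,GGH26}.

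Linearity, however, can be expensive. An additive code of rate $R$ that is list-recoverable at radius $1-R-\eps$ from input lists of size $\ell$ needs output lists of size $\ell^{\Omega(R/\eps)}$~\cite{CZ25,LMS25,LS25}. A uniformly random code needs only $\ell/\eps$. This leaves the following question.

\begin{center}
Can explicit codes match uniformly random codes on every local property?
\end{center}

We answer it positively for LCL properties over constant-size alphabets.

\paragraph{Limits of the Local-to-Global Approach.}
It is natural to try AEL with a nonlinear inner code. Brakensiek, Chen, Putterman, and Zhang~\cite{BCPZ26} showed that a broad class of such instantiations cannot beat the lower bound for additive codes, and they asked for explicit codes with near-optimal list recovery. Two recent works~\cite{BCC26,ELR26} pass this barrier and obtain nearly optimal list sizes, the first by combining subspace designs with local subspace-evasive sets. To our knowledge, no earlier explicit code over a constant-size alphabet attains the random-coding list size itself, or the random-coding threshold for a general local property.

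\subsection{Our Results}

\paragraph{Local Properties.}
Our alphabet is a vector space $\Sigma=\F_q^B$. An LCL property asks for a bounded number of distinct codewords whose symbols satisfy prescribed linear relations in each coordinate. Failing to be list-recoverable is an example, in which the relations are equalities.

In a uniformly random code of rate $R$ there are about $|\Sigma|^{Rmn}$ tuples of $m$ codewords, and each relation holds with probability $1/|\Sigma|$. So the tuples satisfy at most about $Rmn$ relations. We attain this bound explicitly.

\begin{theorem}[Informal, see Corollaries~\ref{cor:rank} and~\ref{cor:lcl}]\label{thm:inf-main}
For every rate $R$, locality $L$, and $\eps>0$, there are explicit codes of rate at least $R$ over a constant-size alphabet in which any $m\le L$ distinct codewords satisfy
\[
\sum_{i=1}^n \rank\bigl(c_1[i],\dots,c_m[i]\bigr)\ \ge\ (1-R-\eps)\,mn .
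\]
Moreover, these codes avoid every $L$-LCL property that a uniformly random code of rate $R+\eps$ avoids with probability at least $1/2$.
\end{theorem}

\paragraph{List Recovery.}
A code $\cC\subseteq\Sigma^n$ is $(\rho,\ell,L)$-\emph{list-recoverable} if, for all $S_1,\dots,S_n\subseteq\Sigma$ of size at most $\ell$, at most $L$ codewords have $c[i]\in S_i$ for at least $(1-\rho)n$ indices $i$.

\begin{theorem}[Informal, see Corollary~\ref{cor:lr} and Theorem~\ref{thm:dec}]\label{thm:inf-lr}
For every $R\in(0,1)$, $\eps\in(0,1-R]$, and $\ell\ge1$, there are explicit codes of rate at least $R$ over a constant-size alphabet that are $(1-R-\eps,\ \ell,\ \lfloor\ell/\eps\rfloor)$-list-recoverable in deterministic polynomial time.
\end{theorem}

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|}
\hline
Codes & Output List Size & Type\\ \hline\hline
Additive codes~\cite{CZ25,LMS25,LS25} & $\ell^{\Omega(R/\eps)}$ & lower bound\\ \hline
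All codes~\cite{BCPZ26} & $(\ell-R)/\eps-1$ & lower bound\\ \hline
Uniformly random codes & $\lfloor\ell/\eps\rfloor$ & existential\\ \hline
\cite{JS25,GGH26} & $(\ell/(R+\eps))^{O(R/\eps+1)}$ & explicit\\ \hline
\cite{BCC26,ELR26} & nearly optimal & explicit\\ \hline
This work & $\lfloor\ell/\eps\rfloor$ & explicit\\ \hline
\end{tabular}
\caption{List recovery at rate $R$ and radius $1-R-\eps$ over large alphabets.}
\end{table}

\begin{remark}[Limitations]
The alphabet size is independent of the block length, but it is triply exponential in a polynomial of the locality and the inverse slack. We say nothing about a prescribed small alphabet. Also, our benchmark is the random code without expurgation. The best possible list size~\cite{BCPZ26} can be smaller than ours by an additive term of about $R/\eps$.
\end{remark}

\paragraph{Sources of the Techniques.}
The reverse Taylor expansion, and its use with monomials in many derivatives, come from the hidden-derivative method of Brakensiek, Chen, Putterman, Zhang, and Zheng for Reed--Solomon codes~\cite{BCPZZ26}; see also~\cite{Jer26,HKS26}. Counting zeros of folded Wronskians follows Guruswami and Kopparty~\cite{GK16}, and determinants of monomials go back to Bombieri and Pila~\cite{BP89}. The folding of the Garcia--Stichtenoth tower and the interpolation step of our decoder follow Guruswami and Xing~\cite{GX22}. The pruning step adapts an argument of Hemenway and Wootters~\cite{HW18}. Replacing random functions by low-degree polynomials is the idea behind random algebraic constructions~\cite{Buk15}. Thresholds for uniformly random codes were studied in~\cite{GMRSW22}.

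Our contribution is the construction, together with a zero estimate that has the optimal leading constant and holds for \emph{every} tuple of distinct messages.

\subsection{Organization}
Section~\ref{sec:overview} outlines the argument, and Section~\ref{sec:prelim} collects the facts we need about function fields. Section~\ref{sec:main} gives the construction and proves the main theorem. Section~\ref{sec:cons} derives Theorems~\ref{thm:inf-main} and~\ref{thm:inf-lr}.

\section{Technical Overview}\label{sec:overview}

A message is a tuple $f=(f_1,\dots,f_N)$ of functions of degree at most $k$ on a curve. Since $N$ is large, each $f_j$ belongs to a code of very low rate, and distinct messages take distinct values at almost every point. We compress the value $f(\alpha)\in\F_q^N$ to one field element by a polynomial hash $G_b$ with seed $b$. A coordinate of the code is an orbit of an automorphism $\sigma$. Each orbit contains one long run of points for every seed in a grid of side $\Delta$. Further runs record unhashed values, which makes the encoding injective.

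A tuple of $m$ messages has about $mNk$ degrees of freedom. We must show that its outputs satisfy at most about $mNk$ scalar relations. The direct approach is a Wronskian of the functions $G_b(f)$. This loses at least the degree of $G_b$, whereas we cannot afford any constant factor.

We therefore take the folded Wronskian $W$ of a large space of monomials in the derivatives of the messages. Three observations let us count its zeros.

\emph{Relations reveal the seed.} Suppose that the $m$ symbols at a coordinate satisfy $t$ relations. Then $t$ entries of the seed are rational functions of the message values and the other entries. Polynomials of degree $O(\Delta)$ can thus separate $\Delta^t$ runs. So a space that grows little under multiplication by these polynomials retains only an $O(\Delta^{-t})$ fraction of its dimension on a typical run. The degree of the hash affects only the hidden constant.

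\emph{Derivatives turn this saving into multiplicity.} The reverse Taylor expansion extends the same reasoning modulo the $M$th power of a local parameter, at the cost of a factor $e^{M/\Delta}$. Hence $W$ vanishes to order about $t\Delta\ln\Delta$ per column. The hidden constant now sits inside a logarithm and becomes negligible.

\emph{Dependencies among the messages do no harm.} The messages may satisfy unknown differential equations. We use only standard monomials, which are closed under division. Under a geometric weighting, their average degree is at most about $\Delta\ln\Delta$ per function, whatever the equations are.

Comparing the zeros and poles of $W$, the factor $\Delta\ln\Delta$ cancels and leaves the first-moment bound.

\section{Preliminaries}\label{sec:prelim}

\subsection{Codes and Local Properties}
Let $\Sigma=\F_q^B$. The rate of $\cC\subseteq\Sigma^n$ is $\frac1n\log_{|\Sigma|}|\cC|$. A family of codes with unbounded lengths is \emph{explicit} if it has an injective encoder computable in deterministic time $\mathrm{poly}(n)$. All parameters other than $n$ are constants. A \emph{uniformly random code of rate $R$} includes each word independently with probability $|\Sigma|^{-(1-R)n}$.

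\begin{definition}[LCL Property]
A \emph{local profile} of size $m$ is a tuple $\cV=(V_1,\dots,V_n)$ of subspaces of $\F_q^m$. Words $c_1,\dots,c_m$ \emph{satisfy} $\cV$ if $(c_1[i]_p,\dots,c_m[i]_p)\in V_i$ for every coordinate $i$ and each of the $B$ positions $p$. A code \emph{contains} $\cV$ if some $m$ distinct codewords satisfy it. An $L$-\emph{LCL property} $\cP$ is a set of profiles of size at most $L$. A code \emph{avoids} $\cP$ if it contains none of them.
\end{definition}

Identifying $\Sigma$ with $\F_{q^B}$, this covers the properties of~\cite{JS25} whose constraints lie in a subfield $\F_{q_0}\subseteq\F_q$.

\subsection{The Garcia--Stichtenoth Tower}
We refer to~\cite{Sti09} for background on function fields. Let $\kappa>2$ be a prime power and $q=\kappa^2$. For $r\ge1$, put $n=\kappa^r$ and $B=\kappa-1$. Let $F=\F_q(x_1,\dots,x_r)$, where
\[
x_{i+1}^{\kappa}+x_{i+1}=\frac{x_i^{\kappa}}{x_i^{\kappa-1}+1}.
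\]

\begin{fact}[\cite{GS96,SAK01}; see also~\cite{GX22}]\label{fct:gs}
The extension $F/\F_q(x_1)$ is separable of degree $\kappa^{r-1}$, and $F$ has genus at most $n$. The function $x_1$ has a unique pole $P_\infty$, which is rational. Each place $x_1=\beta$ with $\beta\in\F_q$ and $\beta^\kappa+\beta\ne0$ splits completely. This gives $nB$ rational \emph{evaluation places}, which are identified by their coordinates in $\F_q^r$. For $k<nB$, the values of a basis of $\cL(kP_\infty)$ at these places can be computed in time $\mathrm{poly}(n)$.
\end{fact}

Riemann's inequality gives $\dim\cL(kP_\infty)\ge k-n+1$.

Let $\gamma$ generate $\F_\kappa^*$. The map $\sigma\colon x_i\mapsto\gamma x_i$ preserves the defining equations, so it is an automorphism of order $B$. It fixes $P_\infty$. Let $K$ be its fixed field. Since $x_1\ne0$ at the evaluation places, they form $n$ orbits
\[
\{\alpha_{i,p}=\gamma^p\alpha_{i,0}: 0\le p<B\},\qquad i\in[n].
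\]
The element $x=x_1^{B}\in K$ is separating, and $[F:\F_q(x)]\le n$. When working with orbit $i$, we write $T=x-x(\alpha_{i,0})\in K$. This is a local parameter at every place of the orbit. The $T$-expansion of $\sigma u$ at $\alpha_{i,p}$ equals that of $u$ at $\alpha_{i,p+1}$.

\begin{lemma}[Folded Wronskian]\label{lem:wr}
If $u_1,\dots,u_h\in F$ are linearly independent over $K$, then $\det(\sigma^{l}u_j)_{0\le l<h,\,j\in[h]}\neq0$.
\end{lemma}
\begin{proof}
We use induction on $h$. Suppose $\sum_j\beta_j\sigma^lu_j=0$ for $0\le l<h$, where $\beta\in F^h$ is nonzero. By induction we may normalize $\beta_h=1$. Subtracting $\sigma$ of each equation from the next gives $\sum_{j<h}(\beta_j-\sigma\beta_j)\sigma^lu_j=0$ for $1\le l<h$. By induction every $\beta_j$ lies in $K$. The equation for $l=0$ now contradicts independence.
\end{proof}

\begin{lemma}\label{lem:lattice}
Let $V\subseteq F$ be a $K$-subspace, and let $\Lambda$ consist of its elements that are regular on orbit $i$. The expansions modulo $T^M$ of the elements of $\Lambda$ on that orbit form an $\F_q[T]$-module of $\F_q$-dimension at most $M\dim_KV$.
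\end{lemma}
\begin{proof}
The orbit is the set of places above one rational place of $K$, whose valuation ring $O$ has uniformizer $T$. The functions regular on the orbit form a finitely generated $O$-module. So $\Lambda$ is free over $O$ of rank $\dim_KV$, and the module in question is a quotient of $\Lambda/T^M\Lambda$.
\end{proof}

\subsection{Derivatives}
Since $x$ is separating, there is a unique $\F_q$-algebra homomorphism $F\to F[[Z]]$ that is the identity modulo $Z$ and sends $x$ to $x+Z$. Write it as $u\mapsto\sum_e(\partial_eu)Z^e$. The maps $\partial_e$ are the Hasse derivatives with respect to $x$.

\begin{lemma}\label{lem:der}
There is a $\sigma$-invariant effective divisor $\mathfrak D$ of degree at most $18n$, supported outside the evaluation places, such that $\partial_eu\in\cL(kP_\infty+e\mathfrak D)$ for all $u\in\cL(kP_\infty)$. Moreover, for such $u$ and every evaluation place $\alpha$,
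\begin{equation}\label{eq:taylor}
\sum_{e<M}(-T)^e\,\partial_eu\equiv u(\alpha)\pmod{T^M}\quad\text{at }\alpha .
\end{equation}
\end{lemma}
\begin{proof}
Let $d_Q$ be the different exponent of a place $Q$ over $\F_q(x)$. By the Hurwitz formula, $\sum_Qd_Q\deg Q\le4n$. Let $\mathfrak D=\sum(2d_Q+2)Q$, where the sum is over the ramified places and the poles of $x$. This divisor is $\sigma$-invariant, avoids the evaluation places, and has degree at most $8n+2(4n+n)=18n$.

Fix a place $Q$ with valuation $v$ and local parameter $t$. Write $u^{(j)}$ for the Hasse derivatives with respect to $t$, so that $v(u^{(j)})\ge v(u)-j$. By uniqueness,
\[
\sum_e(\partial_eu)Z^e=\sum_ju^{(j)}X^j,\qquad\text{where $X$ is defined by } Z=\sum_{j\ge1}x^{(j)}X^j .
\]
If $Q$ is outside $\mathfrak D$, the last series has integral coefficients and a unit linear coefficient. Then $X$ is an integral series in $Z$, and regular functions have regular derivatives.

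Otherwise, let $o\ge0$ be the pole order of $x$ at $Q$. Then $v(x^{(1)})=d_Q-2o$ and $v(x^{(j)})\ge-o-j$. Substitute $X=t^{d_Q+2}X'$ and $Z=t^{2d_Q+2-2o}Z'$. In the resulting series for $Z'$, the linear coefficient is a unit, and for $j\ge2$ the $j$th coefficient has valuation at least $(j-2)(d_Q+1)+o\ge0$. So $X'$ is an integral series in $Z'$, which gives $v(\partial_eu)\ge v(u)-e(2d_Q+2)$.

At an evaluation place we take $t=T$, so that $X=Z$. Then~\eqref{eq:taylor} is the truncation of the Taylor expansion of $u(T-T)$.
\end{proof}

\section{Constructions for Local Properties}\label{sec:main}

\subsection{The Code}
Fix $0<R<\lambda<1$, an integer $L\ge2$, and a prime power $q_0$. We choose four more constants in the following order: a small $\eta\in(0,\lambda-R)$, a large integer $N$, a large integer $\Delta$, and a large power $\kappa$ of $q_0$.

Let $E$ be the number of monomials $y^\nu$ of degree less than $L$ in $N$ variables. Fix $\Gamma\subseteq\F_q$ of size $\Delta$. For a \emph{seed} $b\in\Gamma^E$, define
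\[
G_b(y)=\sum_\nu b_\nu\,y^\nu .
\]
Inside $\{0,\dots,B-1\}$, choose the following disjoint intervals:
\begin{itemize}
\item a \emph{plain run} of length $s=\lfloor\lambda B/N\rfloor$ for each $j\in[N]$;
\item a \emph{hashed run} of length $s'=\lfloor(1-\lambda)B/\Delta^E\rfloor$ for each seed $b$.
\end{itemize}

\begin{definition}[The Code $\cC_{R,\lambda}$]
Let $k=\lceil(R+\eta)nB/N\rceil$. A message is a tuple $f=(f_1,\dots,f_N)\in\cL(kP_\infty)^N$. Its codeword $c\in(\F_q^B)^n$ is given by
\[
c[i]_p=\begin{cases}
f_j(\alpha_{i,p})&\text{if $p$ is in plain run $j$,}\\
G_b\bigl(f(\alpha_{i,p})\bigr)&\text{if $p$ is in hashed run $b$,}\\
0&\text{otherwise.}
\end{cases}
\]
\end{definition}

For large $\kappa$ we have $ns>k$, so the plain runs determine the message. The rate is then at least $N(k-n)/(nB)\ge R$. The code is explicit by Fact~\ref{fct:gs}.

\subsection{Main Result}
For codewords $c_1,\dots,c_m$, define
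\[
\Dep_i=\bigl\{a\in[m]: c_a[i]\in\mathrm{span}(c_1[i],\dots,c_{a-1}[i])\bigr\},\qquad
\tau_a=\frac{|\{i:a\in\Dep_i\}|}{n}.
\]
Put $t_i=|\Dep_i|$. The symbols at coordinate $i$ have rank $m-t_i$, and $\sum_it_i=n\sum_a\tau_a$.

\begin{theorem}\label{thm:main}
Let $\xi>0$. Suppose $\eta$ is sufficiently small and $N,\Delta,\kappa$ are sufficiently large, each in terms of the preceding constants. Then for every $n=\kappa^r$, any $m\le L$ distinct codewords of $\cC_{R,\lambda}$ satisfy
\[
\sum_{a=1}^m\min\bigl\{\tau_a-R,\ (1-\lambda)\tau_a\bigr\}\le\xi .
\]
\end{theorem}

For the rest of this section, fix such codewords and let $f^1,\dots,f^m$ be their messages.

\subsection{Standard Monomials}
Put $d=\lceil L\Delta\ln\Delta\rceil$ and $A=\Delta(1+\ln d)$. Introduce variables $Y_{a,j,e}$ for $a\in[m]$, $j\in[N]$, and $0\le e<d$. The variable $Y_{a,j,e}$ has degree $1$ and \emph{weight} $e$. For a polynomial $\mu$ over $K$, let $\mu(f)\in F$ be its value at $Y_{a,j,e}=\partial_ef^a_j$. For a monomial $\mu$, let $\deg_{a,j}\mu$ be its total degree in $Y_{a,j,0},\dots,Y_{a,j,d-1}$.

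Order the variables lexicographically by $(a,j,e)$, and use the induced lexicographic order on monomials. For integers $w,D\ge0$, let $\Mon(w,D)$ be the set of monomials of weight at most $w$ and degree at most $D$. Let $V(w,D)\subseteq F$ be the $K$-span of their values, and let $h(w,D)=\dim_KV(w,D)$.

Let $\St(w,D)$ consist of those $\mu\in\Mon(w,D)$ whose value is outside the $K$-span of the values of smaller monomials in $\Mon(w,D)$. The values of these \emph{standard monomials} form a basis of $V(w,D)$.

Put $\theta=\exp(-1/\Delta)$. Draw a triple $(w,D,\mu)$ with $\mu\in\St(w,D)$ with probability $\theta^{w+D}/\mathcal Z$, where
\[
\mathcal Z=\sum_{w,D\ge0}\theta^{w+D}h(w,D).
\]
This sum converges because $h(w,D)\le(D+1)^{mNd}$.

\begin{lemma}\label{lem:gibbs}
We have $\mathbb E[\deg_{a,j}\mu]\le A$ for all $a,j$, and $\mathbb E[D]\le2LNA$.
\end{lemma}
\begin{proof}
Let $Y$ be a variable of weight $e$, and suppose $Y^l$ divides $\mu\in\St(w,D)$. Then $\mu/Y^l\in\St(w-le,D-l)$. Indeed, an expression for $\mu/Y^l$ in terms of smaller monomials could be multiplied by $Y^l$ to give one for $\mu$. This map on triples is injective, so $\Pr[Y^l\text{ divides }\mu]\le\theta^{l(e+1)}$.

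Summing over $l\ge1$ shows that the expected exponent of $Y$ is at most $\Delta/(e+1)$. Summing over $e<d$ proves the first claim.

Similarly, if $D-\deg\mu\ge l$, then $\mu\in\St(w,D-l)$. Hence $\mathbb E[D-\deg\mu]\le\Delta$, and $\mathbb E[D]\le\Delta+mNA\le2LNA$.
\end{proof}

Set $D_0=\lceil2LNA/\eta\rceil$ and $H=(D_0+1)^{LNd}$. Then $\Pr[D\le D_0]\ge1-\eta$, and $h(w,D)\le H$ whenever $D\le D_0$. The constant $H$ does not depend on $\kappa$, so we may assume $s,s'>H$.

\subsection{Zeros and Poles of the Wronskian}
Fix $w\ge0$ and $D\le D_0$, and write $h=h(w,D)$. By Lemma~\ref{lem:wr},
\[
W=\det\bigl(\sigma^l\mu(f)\bigr)_{0\le l<h,\ \mu\in\St(w,D)}
\]
is a nonzero element of $F$. By Lemma~\ref{lem:der}, column $\mu$ has entries in $\cL(\deg\mu\cdot(kP_\infty+d\mathfrak D))$. So $W$ is regular at the evaluation places, and
\begin{equation}\label{eq:poles}
\sum_{i,p}v_{\alpha_{i,p}}(W)\le(k+18nd)\sum_{\mu\in\St(w,D)}\deg\mu .
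\end{equation}
At $\alpha_{i,p}$, the rows of this matrix are the expansions of the functions $\mu(f)$ at $\alpha_{i,p},\dots,\alpha_{i,p+h-1}$. We call these places the \emph{window} at $p$.

\begin{lemma}[Plain Runs]\label{lem:plain}
If the window at $p$ lies in plain run $j$, then
\[
v_{\alpha_{i,p}}(W)\ge\sum_{\mu\in\St(w,D)}\ \sum_{a\in\Dep_i}\deg_{a,j}\mu .
\]
\end{lemma}
\begin{proof}
For $a\in\Dep_i$, write $c_a[i]=\sum_{a'<a}\beta_{a,a'}c_{a'}[i]$. Then $f^a_j-\sum_{a'<a}\beta_{a,a'}f^{a'}_j$ vanishes on plain run $j$ of orbit $i$. Define
\[
\widetilde Y_{a,j,e}=\sum_{e'\le e}(-T)^{e'-e}\Bigl(Y_{a,j,e'}-\sum_{a'<a}\beta_{a,a'}Y_{a',j,e'}\Bigr).
\]
By~\eqref{eq:taylor} with $M=e+1$, the function $\widetilde Y_{a,j,e}(f)$ vanishes on this run. Also, $\widetilde Y_{a,j,e}-Y_{a,j,e}$ is a $K$-combination of smaller variables of weight at most $e$.

Let $\widetilde\mu$ be obtained from $\mu$ by substituting $\widetilde Y_{a,j,e}$ for $Y_{a,j,e}$, for all $a\in\Dep_i$ and all $e$. Then $\widetilde\mu-\mu$ is a $K$-combination of smaller monomials in $\Mon(w,D)$. So the functions $\widetilde\mu(f)$ arise from the basis $\mu(f)$ by a unitriangular transformation over $K$. Since $\sigma$ fixes $K$, this leaves $W$ unchanged. Every entry of column $\widetilde\mu$ has valuation at least $\sum_{a\in\Dep_i}\deg_{a,j}\mu$ at $\alpha_{i,p}$.
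\end{proof}

We now consider the hashed runs. For $y=(y^1,\dots,y^m)$, let $\Phi(y)$ be the $m\times E$ matrix with entries $(y^a)^\nu$. The points $f^1,\dots,f^m\in F^N$ are distinct, so polynomials of degree less than $m$ interpolate arbitrary values on them. Hence $\Phi(f)$ has rank $m$ over $F$.

Choose a set $J$ of $m$ columns whose minor $\delta(y)$ satisfies $\delta(f)\neq0$. The polynomial $\delta$ has degree at most $L^2$. Call an evaluation place \emph{bad} if $\delta(f)$ vanishes there, and \emph{good} otherwise. If orbit $i$ has $g_i$ bad places, then
\begin{equation}\label{eq:bad}
\sum_ig_i\le L^2k .
\end{equation}
Put $D_1=L^3\Delta$ and $M_0=0$. For $1\le t\le L$, put $M_t=\lfloor(t-\eta)\Delta\ln\Delta\rfloor\le d$.

\begin{lemma}[Hashed Runs]\label{lem:hash}
Let $t=t_i$ and $M=M_t$. The sum of $v_{\alpha_{i,p}}(W)$ over all $p$ in hashed runs is at least
\[
M\Bigl[\bigl((s'-H)\Delta^E-g_i\bigr)\,h(w,D)\ -\ (2L)^Ls'\Delta^{E-t}\,h(w+M,D+D_1)\Bigr].
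\]
\end{lemma}
\begin{proof}
We may assume $t\ge1$. Let $\Omega$ be the set of good places in the hashed runs of orbit $i$. We work in the ring $(\F_q[T]/T^M)^\Omega$. Let $\Lambda$ and $\Lambda'$ be the images in this ring of those elements of $V(w,D)$ and $V(w+M,D+D_1)$, respectively, that are regular on the orbit. By Lemma~\ref{lem:lattice},
\[
\dim_{\F_q}\Lambda'\le M\,h(w+M,D+D_1).
\]
For $\alpha\in\Omega$, let $b(\alpha)$ be its seed, let $y(\alpha)=(f^a_j(\alpha))_{a,j}$, and let $z(\alpha)=\Phi(y(\alpha))\,b(\alpha)\in\F_q^m$. Thus $z(\alpha)$ lists the entries of the $m$ codewords at $\alpha$. All these vectors lie in one subspace of dimension $m-t$.

\emph{Step 1: if $P$ is a polynomial over $\F_q$ of degree at most $D_1$, then $P(y(\cdot))\,\Lambda\subseteq\Lambda'$.}
Substitute $\sum_{e<M}(-T)^eY_{a,j,e}$ for $y^a_j$ in $P$. In the result, each monomial of weight $l$ comes with the factor $T^l$. Discard the terms with $l\ge M$ and evaluate at $f$. We obtain an element of $V(M,D_1)$ that is regular on the orbit. By~\eqref{eq:taylor}, it is congruent to $P(y(\alpha))$ modulo $T^M$ at every $\alpha\in\Omega$. The claim follows because $V(M,D_1)\cdot V(w,D)\subseteq V(w+M,D+D_1)$.

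\emph{Step 2: separating the runs.}
Fix the entries of the seed outside $J$. By Cramer's rule, for $\nu\in J$ the quantity $\delta(y)b_\nu$ is a polynomial of degree at most $L^2$ in $y$ and at most $1$ in $z$.

Let $\mathbf 1_b$ be the indicator function on $\Omega$ of run $b$. It is the indicator of the seed entries outside $J$, multiplied by a product of $m$ Lagrange polynomials of degree $\Delta-1$ in the entries inside $J$. After multiplication by $\delta(y)^{m\Delta}$, this product becomes a polynomial of degree at most $D_1$ in $y$ and at most $m\Delta$ in $z$.

Let $\Psi\subseteq\F_q^\Omega$ be spanned by the products of a function of the seed entries outside $J$ with a polynomial of degree at most $m\Delta$ in $z$. Since $z$ ranges over a space of dimension $m-t$,
\[
\dim\Psi\le\Delta^{E-m}(m\Delta+1)^{m-t}\le(2L)^L\Delta^{E-t}.
\]
By Step 1, $\delta(y)^{m\Delta}\,\mathbf 1_b\Lambda$ lies in the span of $\Psi\cdot\Lambda'$ for every $b$. The function $\delta(y)$ is nonzero throughout $\Omega$, and the spaces $\mathbf 1_b\Lambda$ have disjoint supports. Therefore
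\begin{equation}\label{eq:sep}
\sum_b\dim_{\F_q}(\mathbf 1_b\Lambda)\le(2L)^L\Delta^{E-t}\,M\,h(w+M,D+D_1).
\end{equation}

\emph{Step 3: counting zeros.}
Suppose the window at $p$ lies in run $b$ and contains $h'$ good places. The valuation $v_{\alpha_{i,p}}(W)$ is the $\F_q$-dimension of the cokernel of the corresponding $h\times h$ matrix over $\F_q[[T]]$. Keep only the good rows and reduce modulo $T^M$. The new cokernel is a quotient of the old one, and the new column module lies in a projection of $\mathbf 1_b\Lambda$. Thus
\[
v_{\alpha_{i,p}}(W)\ge Mh'-\dim_{\F_q}(\mathbf 1_b\Lambda).
\]
Each hashed run contains between $s'-H$ and $s'$ windows, and each bad place lies in at most $h$ windows. Summing over the windows and applying~\eqref{eq:sep} proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Define
\[
\omega_a=\frac1{NA}\sum_{j=1}^N\mathbb E\bigl[\mathbf 1_{D\le D_0}\deg_{a,j}\mu\bigr].
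\]
By Lemma~\ref{lem:gibbs}, $\omega_a\in[0,1]$. Shifting the indices of summation gives, for $t\ge1$,
\[
\frac1{\mathcal Z}\sum_{w,D}\theta^{w+D}h(w+M_t,D+D_1)\le\theta^{-M_t-D_1}\le\exp(L^3)\,\Delta^{t-\eta}.
\]
Insert Lemmas~\ref{lem:plain} and~\ref{lem:hash} into~\eqref{eq:poles}, noting that each plain run contains at least $s-H$ windows. Multiply by $\theta^{w+D}/(\mathcal ZnBA)$ and sum over $w\ge0$ and $D\le D_0$. Using~\eqref{eq:bad}, $s'\Delta^E\le B$, and $M_t\le LA$, we obtain
\begin{multline*}
\frac{(s-H)N}{B}\sum_a\tau_a\omega_a
+\Bigl(\frac1n\sum_i\frac{M_{t_i}}A\Bigr)\Bigl[(1-\eta)\frac{(s'-H)\Delta^E}{B}-\frac{(2L)^L\exp(L^3)}{\Delta^{\eta}}\Bigr]\\
\le\ \frac{(k+18nd)N}{nB}\sum_a\omega_a+\frac{L^3k}{nB}.
\end{multline*}
As $\kappa\to\infty$ with the other constants fixed, we have, uniformly in $n$,
\[
\frac{(s-H)N}B\to\lambda,\qquad\frac{(s'-H)\Delta^E}B\to1-\lambda,\qquad\frac{(k+18nd)N}{nB}\to R+\eta .
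\]
As $\Delta\to\infty$, we have $\Delta^{-\eta}\to0$ and $M_t/A\to t-\eta$ for $1\le t\le L$. Finally, $k<ns$ gives $k/(nB)\le1/N$. Therefore
\[
\lambda\sum_a\tau_a\omega_a+(1-\lambda)\sum_a\tau_a\le R\sum_a\omega_a+O(L\eta)+\frac{L^3}N+o_{\Delta\to\infty}(1)+o_{\kappa\to\infty}(1).
\]
The error terms are uniform in $n$ and in the codewords. Choosing $\eta,N,\Delta,\kappa$ in this order makes their sum at most $\xi$. So
\[
\sum_a\bigl[\omega_a(\tau_a-R)+(1-\omega_a)(1-\lambda)\tau_a\bigr]\le\xi .
\]
Each summand is a convex combination of $\tau_a-R$ and $(1-\lambda)\tau_a$, and the theorem follows.\qed

\section{Consequences}\label{sec:cons}

\subsection{Matching Uniformly Random Codes}

\begin{corollary}\label{cor:rank}
Let $R\in(0,1)$, $\eps\in(0,1-R)$, and $L\ge2$, and let $q_0$ be a prime power. There are a power $q$ of $q_0$, an integer $B$, and explicit codes $\cC\subseteq(\F_q^B)^n$ of rate at least $R$ in which any $m\le L$ distinct codewords satisfy
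\[
\sum_{i=1}^n\rank(c_1[i],\dots,c_m[i])\ge(1-R-\eps/2)\,mn .
\]
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with $\lambda=R+\eps/4$ and $\xi=\eps/4$. Both terms in the minimum are at least $\tau_a-\lambda$. Hence $\frac1n\sum_it_i=\sum_a\tau_a\le\lambda m+\xi\le(R+\eps/2)m$.
\end{proof}

\begin{corollary}\label{cor:lcl}
For large $n$, the code of Corollary~\ref{cor:rank} avoids every $L$-LCL property that a uniformly random code of rate $R+\eps$, with the same length and alphabet, avoids with probability at least $1/2$.
\end{corollary}
\begin{proof}
Suppose $\cC$ contains a profile $\cV$ of size $m\le L$. We show that the random code contains $\cV$ with probability $1-o(1)$, uniformly in $\cV$. We may assume $|\Sigma|\ge L^2$.

Let $X$ be the linear space of $m$-tuples of words satisfying $\cV$, and let $\pi=|\Sigma|^{-(1-R-\eps)n}$. For nonempty $I\subseteq[m]$, let $X_I$ and $V_{i,I}$ be the projections of $X$ and $V_i$ to $I$. Apply Corollary~\ref{cor:rank} to the witnessing codewords indexed by $I$. This gives $\sum_i\dim V_{i,I}\ge(1-R-\eps/2)|I|n$, so
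\[
\pi^{|I|}|X_I|\ge|\Sigma|^{\eps n/2}.
\]
The witnessing codewords are distinct. So for $a\ne a'$, some $V_i$ contains a vector whose entries $a$ and $a'$ differ, and at most a $1/|\Sigma|$ fraction of $X$ has equal words in these two places. Thus at least half of the tuples in $X$ consist of distinct words.

Let $U$ count those tuples that lie in the random code. Then $\mathbb E[U]\ge|X|\pi^m/2$. Consider pairs of tuples in which the second shares exactly its entries in $I$ with the first. There are at most $m^m|X|^2/|X_I|$ such pairs, and each lies in the code with probability $\pi^{2m-|I|}$. By Chebyshev's inequality,
\[
\Pr[U=0]\le\sum_{I\ne\emptyset}\frac{4m^m}{\pi^{|I|}|X_I|}\le4(2L)^L|\Sigma|^{-\eps n/2}.\qedhere
\]
\end{proof}

\subsection{List Recovery}
Corollary~\ref{cor:rank} already yields the list size of a random code. To allow efficient decoding, we use longer plain runs.

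Fix $R\in(0,1)$, $\eps\in(0,1-R]$, and $\ell\ge1$. Put $\rho=1-R-\eps$ and $L=\lfloor\ell/\eps\rfloor+1$. At $\lambda=R/(1-\rho)$ we have $L(1-\lambda)(1-\rho)=L\eps>\ell$. So we can choose $\lambda\in(0,1)$, $R'$, and $\xi>0$ with
\begin{equation}\label{eq:choice}
R<R'<\lambda(1-\rho)\qquad\text{and}\qquad L(1-\lambda)(1-\rho)>\ell+\xi .
\end{equation}
Let $\cC_{R',\lambda}$ be the code given by Theorem~\ref{thm:main} for these values, with $\eta<\lambda(1-\rho)-R'$.

\begin{corollary}\label{cor:lr}
The code $\cC_{R',\lambda}$ is $(1-R-\eps,\ \ell,\ \lfloor\ell/\eps\rfloor)$-list-recoverable.
\end{corollary}
\begin{proof}
Suppose distinct codewords $c_1,\dots,c_L$ each lie in the input lists on at least $(1-\rho)n$ coordinates. Let $\nu_a$ be the fraction of coordinates $i$ where $c_a[i]$ lies in $S_i$ and differs from all of $c_1[i],\dots,c_{a-1}[i]$. Then $\sum_a\nu_a\le\ell$ and $\tau_a\ge1-\rho-\nu_a$.

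The function $\varphi(\tau)=\min\{\tau-R',(1-\lambda)\tau\}$ is nondecreasing and $1$-Lipschitz. By~\eqref{eq:choice}, $\varphi(1-\rho)=(1-\lambda)(1-\rho)$. Hence
\[
\sum_a\varphi(\tau_a)\ge L(1-\lambda)(1-\rho)-\ell>\xi,
\]
which contradicts Theorem~\ref{thm:main}.
\end{proof}

\subsection{Efficient Decoding Algorithms}
Interpolation will confine each component of a message to a subspace with small projections on all coordinates. The next lemma, modeled on~\cite{HW18}, reduces such a subspace to constant dimension.

\begin{lemma}\label{lem:prune}
For every $\zeta\in(0,1)$ and $v\ge1$ there is $s_0$ such that the following holds for all prime powers $q$ and all $s\ge s_0$. For all large $n$, one can construct in polynomial time an $\F_q$-subspace $\cC_0\subseteq(\F_q^s)^n$ of codimension at most $\zeta sn$ with this property: every subspace of $\cC_0$ whose $n$ coordinate projections have dimension at most $v$ has dimension $O_{\zeta,v,q}(1)$.
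\end{lemma}
\begin{proof}
Put $r_0=\lceil32v/\zeta\rceil$ and $s_0=r_0$. For an integer $d_0\ge2$, let $\cC_{\mathrm{in}}\subseteq(\F_q^s)^{d_0}$ be the kernel of a random matrix with $\lfloor\zeta s/4\rfloor d_0\ge\zeta sd_0/8$ rows.

The probability that its relative distance is below $\delta_0=\zeta/16$ is at most $2^{d_0}q^{-\zeta sd_0/16}\le1/4$. There are at most $q^{v(s+r_0)d_0}\le q^{2vsd_0}$ independent $r_0$-tuples of words with rank at most $v$ in every coordinate. Each lies in $\cC_{\mathrm{in}}$ with probability at most $q^{-4vsd_0}$. So exhaustive search finds an inner code of relative distance at least $\delta_0$ that contains no such tuple.

Put $Q=q^{r_0}$ and $\delta_1=\delta_0^2/2$. For a suitable constant $d_0$, take a $d_0$-regular bipartite multigraph with $n_0$ vertices per side, $n\le d_0n_0\le2n$, and normalized second singular value $\lambda_0\le\delta_1/(2Q)$. Powers of the Margulis--Gabber--Galil graphs provide these~\cite{HLW06}. The Tanner code of this graph with inner code $\cC_{\mathrm{in}}$ has at most $\zeta sn$ checks. Its relative distance is at least $\delta_0(\delta_0-\lambda_0)\ge\delta_1$, by the expander mixing lemma. Obtain $\cC_0$ by fixing all but $n$ edges to zero.

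Let $U\subseteq\cC_0$ be a nonzero subspace with projections of dimension at most $v$. Its restriction to the edges at any vertex has dimension less than $r_0$. Color each edge on which $U$ is nonzero by a nonzero functional on $U$ that depends only on that edge. At least $\delta_1d_0n_0$ edges are colored, and each vertex sees at most $Q$ colors.

Let $\beta n_0$ be the largest number of left vertices that see a single color. Summing the expander mixing lemma over the colors gives $\delta_1\le Q(\beta+\lambda_0)$, so $\beta\ge\delta_1/(2Q)$. Passing to the kernel of that color lowers $\dim U$ by one, and it lowers the local dimension at $\beta n_0$ left vertices. The local dimensions on the left sum to at most $r_0n_0$. Repeating this step shows that $\dim U\le2Qr_0/\delta_1$.
\end{proof}

\begin{theorem}\label{thm:dec}
For large $\kappa$, the code $\cC_{R',\lambda}$ has an explicit subcode of rate at least $R$ that is $(1-R-\eps,\ell,\lfloor\ell/\eps\rfloor)$-list-recoverable in deterministic polynomial time.
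\end{theorem}
\begin{proof}
Choose a constant $v$ with $\lambda(1-\rho)>R'+\eta+\ell/v$, and put $k'=n+\lfloor\ell ns/v\rfloor$. For large $\kappa$,
\begin{equation}\label{eq:interp}
(1-\rho)n(s-v)>k+k'.
\end{equation}
Take $\cC_0$ from Lemma~\ref{lem:prune} with $\zeta=R'-R$. Keep those messages for which, for every $j$, the word formed by plain run $j$ lies in $\cC_0$. These conditions are linear and lower the rate by at most $\zeta$. The list size bound is inherited from Corollary~\ref{cor:lr}.

Given the input lists, treat each $j\in[N]$ separately. Find $Q_0,\dots,Q_{v-1}\in\cL(k'P_\infty)$, not all zero, such that
\[
\sum_{l<v}Q_l(\alpha_{i,p})\,y_{p+l}=0
\]
for all $i$, all $y\in S_i$, and all intervals $\{p,\dots,p+v-1\}$ in plain run $j$. A solution exists because there are at least $v(k'-n+1)>\ell ns$ unknowns. By linear algebra, compute
\[
U_j=\Bigl\{u\in\cL(kP_\infty):\sum_{l<v}Q_l\,\sigma^lu=0\Bigr\}.
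\]
If the message $f$ belongs in the output list, then $\sum_lQ_l\sigma^lf_j\in\cL((k+k')P_\infty)$ has more than $k+k'$ zeros by~\eqref{eq:interp}. Hence $f_j\in U_j$.

By Lemma~\ref{lem:wr}, the $K$-span of $U_j$ has dimension less than $v$. By Lemma~\ref{lem:lattice} with $M=1$, its values on each orbit span an $\F_q$-space of dimension less than $v$. Restriction to plain run $j$ is injective on $\cL(kP_\infty)$. So by Lemma~\ref{lem:prune}, the elements of $U_j$ whose restriction lies in $\cC_0$ form a space of constant dimension.

The decoder enumerates the product of these $N$ spaces, which has constant size. It encodes each candidate and outputs those with enough agreement.
\end{proof}

\end{document}
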